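\documentclass[twocolumn,amsmath,amssymb,aps,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\KL}{\mathrm{KL}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Bourgain's distortion estimate in an arbitrary Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the distortion of trees in any infinite-dimensional Banach space,
from above and below, by a linear invariant. This replaces uniform convexity
in Bourgain's estimate by a necessary and sufficient condition. We also show
that the binary tree of depth $n$ has distortion $(\ln n)^{1/q+o(1)}$, where
$q$ is the infimum of the power types of the equivalent uniformly convex
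norms. Bourgain's theorem thus has a converse with an arbitrarily small loss
in the exponent, and this loss is unavoidable.
\end{abstract}

\maketitle

Let $X$ be a real infinite-dimensional Banach space with unit ball $B_X$, and
write $c_X(A)$ for the infimum of
$\mathrm{Lip}(\varphi)\,\mathrm{Lip}(\varphi^{-1})$ over the injections
$\varphi$ of a finite metric space $A$ into $X$. The $b$-ary tree $T_{n,b}$ is
the set of words of length at most $n$ over $[b]=\{1,\dots,b\}$, with its graph
metric, and $T_n=T_{n,2}$. We write $s\preceq t$ when $s$ is a prefix of $t$,
and $t|k$ for the prefix of length $k$.

Let $\delta_X(\varepsilon)$ be the infimum of $1-\|x+y\|/2$ over unit vectors
with $\|x-y\|\ge\varepsilon$. A norm is uniformly convex of type $p\ge2$ when
$\delta_X(\varepsilon)\gtrsim\varepsilon^p$, and Bourgain \cite{Bourgain}
proved that in this case
\begin{equation}\label{eq:B}
c_X(T_n)\gtrsim(\ln n)^{1/p}.
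\end{equation}
Let $q(X)\in[2,\infty]$ be the infimum of the $p$ for which $X$ has such an
equivalent norm. Our first result is that the exponent obtained by optimizing
\eqref{eq:B} is the right one in every space.

\begin{theo}\label{theo:exp}
There is a universal constant $C$ such that for every $X$ and every finite
tree $T$ with positive edge lengths,
\[c_X(T)\le C\,c_{\ell^2}(T)^{2/q(X)}.\]
Consequently
\[c_X(T_n)=(\ln n)^{1/q(X)+o(1)},\]
and \eqref{eq:B} implies that $X$ has an equivalent uniformly convex norm of
type $p+\varepsilon$ for each $\varepsilon>0$. For no $p\ge2$ does this
implication hold with $\varepsilon=0$.
\end{theo}

To go beyond the exponent we use a tree version of James' criterion for
super-reflexivity \cite{James}. An \emph{$(N,b)$-system} with weights
$a_1,\dots,a_N\ge0$ consists of vectors $y_t\in B_X$ for $t\in[b]^N$, and
functionals $f_s\in B_{X^*}$ for $s\in[b]^k$, $1\le k\le N$, such that
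\[|f_s(y_t)-a_k\mathbf 1_{s\preceq t}|\le 1/N.\]
Let $V_X(N,b)$ be the supremum of $a_1+\dots+a_N$ over all such systems. Zero
vectors show that $V_X(N,b)\ge1$.

\begin{theo}\label{theo:main}
Fix $X$ and $\varepsilon>0$. For all large $N$, with $n=2^{N-1}$,
\begin{gather}
c_X(T_n)\lesssim\frac{N}{V_X(N,4^n)}\lesssim
c_X\big(T_{\lceil n^{1+\varepsilon}\rceil}\big),\label{eq:bin}\\
\sup_b c_X(T_{n,b})\asymp\frac{N}{\inf_b V_X(N,b)}.\label{eq:all}
\end{gather}
In particular, \eqref{eq:B} holds if and only if
\begin{equation}\label{eq:iff}
V_X\big(N,2^{2^N}\big)\lesssim N^{1-1/p}.
\end{equation}
\end{theo}

The constants are universal in the upper bounds on distortion, and depend on
$X$ and $\varepsilon$ in the lower bounds. We do not remove the shift from $n$
to $n^{1+\varepsilon}$ in \eqref{eq:bin}; it has no effect on rates such as
$(\ln n)^\alpha(\ln\ln n)^\beta$.

Estimate \eqref{eq:B} was reproved by Matou\v{s}ek \cite{Matousek} and by
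Kloeckner \cite{Kloeckner}, whose self-improvement argument is close to that
of \cite{JS}. It has been extended to countably branching trees and to metric
targets \cite{BZ,BG}. Matching embeddings are known in $L^p$
\cite{Bourgain,Matousek,LNP}. Through the Maurey--Pisier theorem \cite{MP} they
give an upper bound in any $X$, but with the Rademacher cotype index, which can
be smaller than $q(X)$ (see \cite[Chapter 12]{PisierBook}). Mendel and Naor
\cite{MN} characterized type $p$ renormability by Markov convexity, which
involves all Markov chains. To our knowledge, trees alone were not known to
determine $q(X)$, beyond Bourgain's theorem that they detect whether it is
finite. Our embedding uses the path decompositions of \cite{Matousek,LNP}.
Biorthogonal systems indexed by trees were used for embeddings in \cite{BKL},
and Lemma \ref{lemm:mu} below is a finite substitute for the iterated weak
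limits of that paper.

\begin{proof}[Proof of Theorem \ref{theo:exp}]
The first step is in the spirit of \cite{MP}: the critical exponent is
attained inside $X$.

\begin{lemm}\label{lemm:crit}
For all $N$ and $b$, $V_X(N,b)\ge2^{-10}N^{1-1/q(X)}$.
\end{lemm}

The second step turns systems into embeddings. View the edges of a finite
rooted tree as real intervals, and partition the set of edges into descending
paths, called \emph{strands}. For a point $x$ inside an edge, let $\ell(x)$ be
its distance to the top of its strand. The tree is \emph{$N$-tame} if the
strands can be chosen so that, in every descending segment $I$ of length $|I|$,
the points with $\ell(x)>2^{-N}|I|$ have measure at least $|I|/8$.

\begin{lemm}\label{lemm:emb}
There are universal constants $N_0,C$ such that, if $N\ge N_0$ and $T$ is
$N$-tame, then for some $b$
\[c_X(T)\le CN/V_X(N,b).\]
If $n=2^{N-1}$, all the trees $T_{n,L}$ are $N$-tame, and for $T=T_n$ one can
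take $b=4^n$.
\end{lemm}

Lee, Naor and Peres \cite{LNP} proved that every $T$ has a partition into
strands and a number $\eta\in(0,1)$, with $\ln(2/\eta)$ at most a universal
multiple of $c_{\ell^2}(T)^2$, such that the following holds: at least half of
any path $I'$ between two vertices is covered by strands meeting it in length
at least $\eta|I'|$.

This makes $T$ $N$-tame as soon as $2^{-N}<\eta/8$. Indeed, if an edge meets
$I$ in length at least $|I|/4$, use the lower half of this intersection.
Otherwise $I$ contains a path $I'$ between vertices with $|I'|\ge|I|/2$, and we
use the lower halves of its intersections with the above strands. Lemmas
\ref{lemm:crit} and \ref{lemm:emb} now give the first assertion.

Since $c_{\ell^2}(T_n)^2\lesssim\ln n$ (see Remark \ref{rema:H}), we get
$c_X(T_n)\lesssim(\ln n)^{1/q(X)}$. Thus \eqref{eq:B} forces $q(X)\le p$. As
\eqref{eq:B} holds for all $p>q(X)$, the formula for $c_X(T_n)$ follows. The
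last assertion is given by an example.

\begin{lemm}\label{lemm:ex}
Let $p\ge2$ and let $X$ be the $\ell^2$-sum, over $i\ge1$, of the spaces
$\ell^{p+1/i}$ of dimension $2^{i^2}$. Then $X$ satisfies \eqref{eq:B} but has
no equivalent uniformly convex norm of type $p$.
\end{lemm}

All lemmas are proved at the end of the paper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The upper bounds on distortion are in Lemma \ref{lemm:emb}. If $q(X)=\infty$,
the lower bounds follow from Lemma \ref{lemm:crit}. Otherwise we may assume
that $X$ is uniformly convex of some type, since a renorming changes $c_X$ and
$V_X$ by bounded factors.

\begin{lemm}\label{lemm:low}
Let $X$ be uniformly convex of some type. If $N\ge N_1(X)$, $n=2^{N-1}$,
$b\ge2$ and $L=b^{n^3}$, then
\[c_X(T_{n,L})\ge\frac{\delta_X(1/2)}{16}\,\frac{N}{V_X(N,b)}.\]
\end{lemm}

This gives \eqref{eq:all}. Replacing each letter of $[2^h]$ by its $h$ binary
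digits followed by $h$ fixed digits shows that
\begin{equation}\label{eq:code}
c_X(T_{n,2^h})\le2\,c_X(T_{2hn}).
\end{equation}
Assume $\varepsilon\le1$ and put $M=\lfloor\varepsilon N/5\rfloor$,
$m=2^{M-1}$ and $b=4^n$. By the lemma and \eqref{eq:code},
\[c_X(T_{4nm^4})\gtrsim M/V_X(M,b),\]
and $4nm^4\le n^{1+\varepsilon}$ for large $N$. Finally
$V_X(N,b)\ge\frac MNV_X(M,b)$: multiply the functionals of an $(M,b)$-system by
$M/N$, set $y_t=y_{t|M}$, and set $f_s=0$ on the new levels. This proves
\eqref{eq:bin}. The equivalence with \eqref{eq:iff} follows because $c_X(T_n)$
is non-decreasing.
\end{proof}

\begin{rema}
If $X$ is uniformly convex of type $p$, there is $c>0$ such that for all $x,y$
\begin{equation}\label{eq:uc}
\|y\|^p\ge\|x\|^p+J_x(y-x)+c\|y-x\|^p,
\end{equation}
where $J_x$ is any subgradient of $\|\cdot\|^p$ at $x$. This follows from the
midpoint inequality
$\frac12(\|x\|^p+\|y\|^p)-\|\frac{x+y}2\|^p\gtrsim\|x-y\|^p$ of \cite{BCL}.
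Given a system, take $t$ uniform in $[2]^N$. The $k$-th increment of the
martingale $\E[y_t\mid(t|k)]$ has norm at least $a_k/2-2/N$, as one sees by
applying $f_{t|k}$. Hence \eqref{eq:uc} and H\"older's inequality give
\eqref{eq:iff}, so Theorem \ref{theo:main} contains Bourgain's estimate.
\end{rema}

\begin{rema}\label{rema:H}
In Hilbert space, the bound $\frac1{2\sqrt2}(\log_2n)^{1/2}+\mbox{l.o.t.}$ of
\cite{Kloeckner} can be replaced by the sharp
\[c_{\ell^2}(T_n)^2=\ln n+O(1).\]
For the upper bound, take Bourgain's map
$v\mapsto\sum_{j=1}^{|v|}\sqrt{|v|-j+1}\,e_{v|j}$, with the $e_s$ orthonormal.
It contracts distances by a factor at most $2$, and its squared edge lengths
are at most $\sum_{i\le n}(\sqrt i-\sqrt{i-1})^2=\frac14\ln n+O(1)$.

Conversely, let $\varphi$ be $D$-Lipschitz and non-contracting, and let
$\omega$ be a uniform leaf. Write $\E_j$ for conditioning on $\omega|j$, and
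let $\kappa_{t,j}$ be the $L^2$ norm of $(\E_j-\E_{j-1})\varphi(\omega|t)$. It
vanishes for $t<j$, and $\sum_j(\kappa_{t,j}-\kappa_{t-1,j})^2\le D^2$ by
orthogonality. Hardy's inequality, applied for each $j$, gives
\[\sum_{t=1}^n\sum_{i=1}^t\frac{\kappa_{t,t+1-i}^2}{i^2}\le4nD^2.\]
Two random paths that agree up to depth $t-h$ and then continue independently
are, at depth $t$, at expected distance at least $2(h-1)$. Hence
$\sum_{i\le h}\kappa_{t,t+1-i}^2\ge2(h-1)^2$ for all $h\le t$. By Abel
summation the inner sum above is at least
$\sum_{i=2}^t(4i-6)/i^2=4\ln t-O(1)$. Therefore $D^2\ge\ln n-O(1)$.
\end{rema}

\begin{proof}[Proof of Lemma \ref{lemm:emb}]
In $T_{n,L}$, take the edges as strands. The points of $I$ with
$\ell(x)\le2^{-N}|I|$ have measure at most $n2^{-N}|I|=|I|/2$, so this tree is
$N$-tame.

Now let $T$ be any $N$-tame tree, and let $|x|$ be the distance from $x$ to the
root. For $j\in\mathbb Z$, a \emph{$j$-cell} is a connected component of a set
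$\{\nu2^j<|x|\le(\nu+1)2^j\}$, with $\nu\ge0$ an integer. Write $Q_j(x)$ for
the $j$-cell containing $x$.

Given distinct vertices $u,v$ with last common ancestor $w$, name them so that
$h=d(w,u)\ge d(u,v)/2$, and define integers $j,i$ by
\begin{equation}\label{eq:scale}
h/8<2^j\le h/4,\qquad iN<j\le(i+1)N.
\end{equation}
Let $\mathcal I$ be the finite set of all $i$ so obtained. Our \emph{letters}
are subsets of $T$: the whole tree, the strands, and the $j$-cells with
$iN\le j\le(i+1)N$ for some $i\in\mathcal I$. Take $b$ at least the number of
letters, and identify them with elements of $[b]$. For $T_n$ we have
$\mathcal I\subset\{-1,0\}$, so there are at most $(2N+3)2^{N+n+1}\le4^n$
letters.

Put $V=V_X(N,b)$ and $\alpha=V/(4N)$, and fix a system with $\sum a_k\ge V/2$.
Since $\sum\lfloor a_k/\alpha\rfloor\ge N$, there are integers
$0\le m_k\le a_k/\alpha$ with $\sum m_k=N$. Level $k$ of the system will take
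care of $m_k$ consecutive scales, by visiting them in turn. Set
\[\sigma_{i,k}=iN+m_{k+1}+\dots+m_N\qquad(0\le k\le N).\]

For $i\in\mathcal I$, define a word $W_i(x)$ of length $N$ as follows. If
$m_k=0$, its $k$-th letter is $T$. Otherwise let $\sigma=\sigma_{i,k}$ and
$\nu2^\sigma<|x|\le(\nu+1)2^\sigma$. The $k$-th letter is $Q_\sigma(x)$ if
$\nu$ is even. If $\nu$ is odd it is $Q_{\sigma+e}(x)$, where
$e\in\{1,\dots,m_k\}$ is congruent to $(\nu+1)/2$ modulo $m_k$. In all cases
this letter contains $x$ and is constant on $\sigma_{i,k}$-cells.

Call $i\in\mathcal I$ \emph{active} at $x$ if
$2^{(i-1)N}<\ell(x)\le2^{(i+1)N}$; at most two indices are. With $P$ the strand
of $x$, put
\[\psi(x)=y_{(P,\dots,P)}+\sum_{i\text{ active at }x}y_{W_i(x)},\]
and let $\varphi(u)$ be the integral of $\psi$ from the root to $u$. The map
$\varphi$ is $3$-Lipschitz.

Fix $u,v,w,h,j,i$ as in \eqref{eq:scale}. Choose $k$ with
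$\sigma:=\sigma_{i,k}<j\le\sigma_{i,k-1}$, so that $1\le j-\sigma\le m_k$. We
claim that some word $s$ of length $k$ has these two properties:
\begin{itemize}
\item its last letter is disjoint from $(w,v]$;
\item it is a prefix of a word used in $\psi(x)$, for $x$ in a subset of
$(w,u]$ of measure at least $2^j/(32m_k)$.
\end{itemize}
Since every letter used at $x$ contains $x$, no word used on $(w,v]$ then
begins with $s$. Hence
\begin{align*}
f_s(\varphi(u)-\varphi(v))&\ge\frac{a_k2^j}{32m_k}-\frac3Nd(u,v)\\
&\ge\Big(\frac V{2048}-3\Big)\frac{d(u,v)}N.
\end{align*}
As $V\ge2^{-10}\sqrt N$ by Lemma \ref{lemm:crit}, this proves the lemma when
$N_0$ is large enough.

It remains to prove the claim. If a strand $P$ meets $(w,u]$ in length more
than $2^j$, take $s=(P,\dots,P)$. Otherwise $\ell\le2^j$ on the lower half of
$(w,u]$. This half contains a segment $K$ whose depths form a dyadic interval
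of length $2^j$. The first $k-1$ letters of $W_i$ are constant on $K$.

Cut $K$ into windows of length $2^\sigma\ge2^{iN}$. By tameness, $i$ is active
on at least one eighth of each window. If $2^{j-\sigma-1}\ge m_k$, then on at
least $\lfloor2^{j-\sigma-1}/m_k\rfloor$ odd windows the $k$-th letter is the
$j$-cell containing $K$. If not, the first window is even, has length more than
$2^j/(2m_k)$, and its $k$-th letter is its own $\sigma$-cell. In both cases a
single cell $Q$ is the $k$-th letter on windows of total length at least
$2^j/(4m_k)$. This cell is connected, meets $(w,u]$ and misses $w$, so it
misses $(w,v]$. The claim follows.
\end{proof}

Lemmas \ref{lemm:crit} and \ref{lemm:low} both produce systems by random
sampling. Consider a finite probability space with a filtration
$\F_0\subset\dots\subset\F_N$ and conditional expectations $\E_i$. An
\emph{$i$-pair} $(\omega,\omega')$ is obtained by drawing an atom of $\F_i$,
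then two independent points in it.

\begin{lemm}\label{lemm:sample}
Let $Y$ be a random vector in $B_X$, and let $g_k\in B_{X^*}$ be
$\F_k$-measurable for $1\le k\le N$. Put $\theta=(2Nb)^{-12N^2}$. Assume that
for all $0\le i<k\le N$, an $i$-pair satisfies
\begin{equation}\label{eq:small}
|\langle g_k(\omega),(Y-\E_iY)(\omega')\rangle|\le1/(2N)
\end{equation}
with probability at least $1-\theta$. Then
\[4V_X(N,b)\ge A:=\E\sum_k\langle g_k,Y-\E_{k-1}Y\rangle.\]
\end{lemm}

\begin{proof}
We may assume $A\ge4$. Put $c_{k,i}=\langle g_k,\E_iY\rangle$ for $i<k$, and
$c_{k,k}=\langle g_k,Y\rangle$. These are at most $2N^2$ random variables with
values in $[-1,1]$. The sum $\sum_k(c_{k,k}-c_{k,k-1})$ has mean $A$ and is at
most $2N$, so it is at least $A-1$ with probability at least $1/(2N)$. Cutting
$[-1,1]$ into $2N$ equal intervals, we find an event $G$ with
$\PP(G)\ge(2N)^{-2N^2-1}$ on which each $c_{k,i}$ is within $1/(2N)$ of a
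constant $\gamma_{k,i}$, and such that
\[\sum_k(\gamma_{k,k}-\gamma_{k,k-1})\ge A-2.\]

We sample from $\PP(\cdot|G)$ along the words over $\{0,\dots,b\}$. Draw an
atom $U_\emptyset$ of $\F_0$. Given $U_s$ with $|s|<N$, draw independently
atoms $U_{s0},\dots,U_{sb}$ of $\F_{|s|+1}$ inside it. For $|t|=N$, draw a
point $\omega_t\in U_t$. Let $i(t,t')$ be the length of the longest common
prefix. For $t\ne t'$, the pair $(\omega_t,\omega_{t'})$ is an $i(t,t')$-pair
for $\PP(\cdot|G)$.

If \eqref{eq:small} fails with probability $\theta_U$ in an atom $U$ of $\F_i$,
then after conditioning on $G$ it fails there with probability at most
\[\min\big(1,\theta_U/\PP(G|U)^2\big)\le\sqrt{\theta_U}/\PP(G|U).\]
The atom $U$ is drawn with probability $\PP(U)\PP(G|U)/\PP(G)$, so the overall
probability of failure is at most $\sqrt\theta/\PP(G)$. Since
$N(b+1)^{2N}\sqrt\theta<\PP(G)$, some sample satisfies \eqref{eq:small} for all
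$t\neq t'$ and all $k>i=i(t,t')$.

Let $y_t=Y(\omega_t)$ and, for $|s|=k$, let $g_s$ be the value of $g_k$ on
$U_s$. Then
\[|g_s(y_t)-\gamma_{k,i(s,t)}|\le1/N.\]
This is immediate if $s\preceq t$. Otherwise it follows from \eqref{eq:small}
for $(\omega_{t'},\omega_t)$, with any $t'\succeq s$. For $s\in[b]^k$, let
$s^0$ be $s$ with its last letter replaced by $0$. If $t\in[b]^N$, then
$i(s^0,t)$ equals $k-1$ when $s\preceq t$, and equals $i(s,t)$ otherwise. With
suitable signs, $f_s=\pm(g_s-g_{s^0})/2$ thus gives a system with weights
$|\gamma_{k,k}-\gamma_{k,k-1}|/2$. Their sum is at least $A/2-1\ge A/4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:crit}]
In a Euclidean space, the vectors $y_t=N^{-1/2}\sum_{k=1}^Ne_{t|k}$ and the
coordinate functionals form a system of total weight $\sqrt N$. Dvoretzky's
theorem and Hahn--Banach therefore settle the case $q(X)=2$. Assume $q(X)>2$
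and $N>16$, and fix $r\in(1,2]$ with $1/r<1-1/q(X)$. It suffices to prove
$V_X(N,b)\ge2^{-10}N^{1/r}$.

Call \emph{walk} an $X^*$-valued martingale $S_0=0,S_1,\dots,S_m$ on a finite
probability space whose steps have norm at most $1$. Pisier
\cite[Section 3]{Pisier} proved that if all walks satisfy
$\|S_m\|_{L^2}\lesssim m^{1/r}$, then $X^*$ has equivalent uniformly smooth
norms of all power types in $(1,r)$. By duality this would give
$1-1/q(X)\le1/r$, so no such bound holds.

For $R\ge1$, let $m(R)$ be the least number of steps of a walk with
$\PP(\max_j\|S_j\|\ge R)\ge1/2$. It is finite, positive and non-decreasing in
$R$. Given any walk, put $\tau_0=0$ and let $\tau_k$ be the first time
$j>\tau_{k-1}$ with $\|S_j-S_{\tau_{k-1}}\|\ge R$, or $\infty$ if there is
none. Let $J$ be the first $k$ with $\tau_k=\infty$. By minimality of $m(R)$,
conditionally on the past at a finite time $\tau_{k-1}$,
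\begin{equation}\label{eq:slow}
\PP\big(\tau_k-\tau_{k-1}\ge m(R)\big)\ge1/2.
\end{equation}
For a walk with $m<m(R)$ steps this gives $\PP(J>k)\le2^{-k}$, while
$\|S_m\|\le(R+1)J$. So $m(R)\gtrsim R^r$ would imply the excluded bound, and we
conclude that $\inf_Rm(R)/R^r=0$.

Put $\lambda=(N/16)^{1/r}>1$. By monotonicity of $m(\cdot)$, the sequence
$m(\lambda^j)/\lambda^{jr}$ also has infimum $0$. Its successive record minima
provide values $R\to\infty$ for which $m:=m(\lambda R)$ satisfies
\[m\le\lambda^rm(R),\qquad m/R^2\to0.\]
Take a walk realizing $m(\lambda R)$ and stop it when its norm reaches
$\lambda R$, so that $\PP(\|S_m\|\ge\lambda R)\ge1/2$. At most $\lambda^r+1$
indices $k\le J$ satisfy $\tau_k-\tau_{k-1}\ge m(R)$. Hence \eqref{eq:slow}
yields $\E J\le2(\lambda^r+1)\le N/4$. With probability at least $1/4$ we
therefore have both $J\le N$ and $\|S_m\|\ge\lambda R$.

Let $\sigma_k=\min(\tau_k,m)$, let $\F_k$ be the past at time $\sigma_k$, and
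set
\[g_k=(S_{\sigma_k}-S_{\sigma_{k-1}})/(R+1)\in B_{X^*}.\]
Choose $Y\in B_X$ with $\langle S_{\sigma_N},Y\rangle\ge\|S_{\sigma_N}\|/2$. As
$\E_{k-1}g_k=0$,
\[\E\sum_k\langle g_k,Y-\E_{k-1}Y\rangle\ge\frac{\lambda R}{8(R+1)}
\ge\frac\lambda{16}.\]
For $x\in X$ and $i<k$, orthogonality of real martingale increments gives
$\E_i\langle g_k,x\rangle^2\le\|x\|^2m/R^2$. Conditioning on $\omega'$, we see
that the left side of \eqref{eq:small} has second moment at most $4m/R^2$. So
Lemma \ref{lemm:sample} applies for large $R$, and
$V_X(N,b)\ge\lambda/64\ge2^{-10}N^{1/r}$.
\end{proof}

To obtain \eqref{eq:small} from an embedding, we change the measure on the
leaves.

\begin{lemm}\label{lemm:mu}
Let $X$ satisfy \eqref{eq:uc}, let $\xi_1,\dots,\xi_n:[L]^n\to B_X$, and let
$\beta>0$. There is a probability $\mu$ of full support on $[L]^n$, whose
density with respect to the uniform one is at most $e^{12p\beta n^2}$, such
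that
\[\mu\big(|f(\xi_j-\E_\mu[\xi_j|v])|>\varepsilon\;\big|\;v\big)
\le2e^{-c\beta\varepsilon^p}\]
for all $j$, $\varepsilon>0$, $f\in B_{X^*}$ and $v\in T_{n,L}$. Here a vertex
stands for the set of leaves below it.
\end{lemm}

\begin{proof}
For a probability $\nu$ on the leaves, write $x^\nu_{j,v}=\E_\nu[\xi_j|v]$, or
$0$ if $\nu(v)=0$. The function
\[\mathcal E(\nu)=\sum_{j,v}\nu(v)\|x^\nu_{j,v}\|^p\]
is continuous. Let $\mu$ maximize $\beta\mathcal E+H$, where $H$ is the
entropy. With $x_{j,v}=x^\mu_{j,v}$, put
\[\psi(\omega)=\sum_j\sum_{v\preceq\omega}
\Big(\|x_{j,v}\|^p+J_{x_{j,v}}\big(\xi_j(\omega)-x_{j,v}\big)\Big).\]
Then $|\psi|\le n(n+1)(1+2p)\le6pn^2$ and $\mathcal E(\mu)=\E_\mu\psi$. By
\eqref{eq:uc}, $\mathcal E(\nu)\ge\E_\nu\psi+\Delta(\nu)$, where
\[\Delta(\nu)=c\sum_{j,v}\nu(v)\|x^\nu_{j,v}-x_{j,v}\|^p.\]

Let $\gamma$ be the probability proportional to $e^{\beta\psi}$, and let $\KL$
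denote relative entropy. Up to a constant independent of $\nu$, the quantity
$\beta\E_\nu\psi+H(\nu)$ equals $-\KL(\nu\|\gamma)$. Maximality of $\mu$
therefore gives
\[\KL(\mu\|\gamma)+\beta\Delta(\nu)\le\KL(\nu\|\gamma)\]
for all $\nu$. Taking $\nu=\gamma$ shows that $\mu=\gamma$, whence the bound on
the density.

Let $U$ be the set of leaves below $v$ where $f(\xi_j-x_{j,v})>\varepsilon$,
and assume it is not empty. Take $\nu$ equal to $\mu$ outside $v$ and to
$\mu(v)\mu(\cdot|U)$ inside. The last inequality implies
\[c\beta\mu(v)\varepsilon^p\le\mu(v)\ln\big(1/\mu(U|v)\big).\]
The same argument for $-f$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:low}]
Let $\varphi:T_{n,L}\to X$ be $1$-Lipschitz and contract distances by a factor
at most $D$. We may assume $D\le N$. Put $\delta=\delta_X(1/2)$ and
$\xi_j(\omega)=\varphi(\omega|j)-\varphi(\omega|(j-1))$.

With $\theta$ as in Lemma \ref{lemm:sample}, apply Lemma \ref{lemm:mu} with
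\[\beta=c^{-1}(2N)^p\ln(2/\theta)\lesssim N^{p+3}\ln b.\]
The deviation probability for $\varepsilon=1/(2N)$ is then at most $\theta$.
For $N$ large, independently of $b$, the density of $\mu$ is at most $L/10$
and $n\theta\le1/10$. From now on expectations refer to $\mu$, and $E_r$
denotes conditioning on $\omega|r$.

For a dyadic interval of integers $I=(r,r+h]\subset(0,n]$, set
\[S_I=\sum_{j\in I}(\xi_j-E_r\xi_j)=(\mathrm{Id}-E_r)\,\varphi(\omega|(r+h)).\]
On leaves below two different children of a vertex of depth $r$, the values of
$S_I$ are at least $2h/D$ apart. The event $\|S_I\|<h/D$ thus has uniform
measure at most $1/L$, and $\mu$-measure at most $1/10$.

For $0\le k<N$, let $r_k(j)$ be the largest multiple of $n2^{-k}$ smaller than
$j$, and let $r_N(j)=j$. For $1\le k\le N$ put
\[z_{j,k}=E_{r_k(j)}\xi_j-E_{r_{k-1}(j)}\xi_j.\]
Then $S_{\{j\}}=z_{j,N}$. If $I$ has length $h=n2^{1-k}\ge2$ and halves
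$I^-<I^+$, then
\[S_I=S_{I^-}+S_{I^+}+\sum_{j\in I^+}z_{j,k}.\]

Write $x=S_{I^-}$ and $y=S_{I^+}$. Choose a functional $f$ norming $x$ and
depending only on $\omega|\max I^-$. With probability at least $7/10$, both
$\|x\|$ and $\|y\|$ are at least $h/(2D)$, and $|f(y)|\le h/(4N)\le\|y\|/2$. In
that case the unit vectors $x/\|x\|$ and $y/\|y\|$ are at least $1/2$ apart, so
\[\|x+y\|\le\|x\|+\|y\|-2\delta\min(\|x\|,\|y\|).\]
It follows that
\[\E\|S_I\|+\frac{\delta h}{2D}\le\E\|S_{I^-}\|+\E\|S_{I^+}\|
+\sum_{j\in I}\E\|z_{j,k}\|.\]
Summing over all dyadic intervals of length at least $2$, the terms $\E\|S_I\|$
telescope and we get
\[\sum_{j=1}^n\sum_{k=1}^N\E\|z_{j,k}\|\ge\frac{\delta n(N-1)}{2D}.\]

Fix $j$ with $\sum_k\E\|z_{j,k}\|\ge\delta N/(4D)$. Apply Lemma
\ref{lemm:sample} with $Y=\xi_j$, with $\F_k$ generated by $\omega|r_k(j)$, and
with $g_k$ an $\F_k$-measurable functional norming $z_{j,k}$. Conditionally on
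$\omega$, hypothesis \eqref{eq:small} is the deviation bound for $\mu$. We
obtain $4V_X(N,b)\ge\delta N/(4D)$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:ex}]
Its unit vector basis shows that the $i$-th summand has cotype $p$ constant at
least $2^{i/(p(p+1))}$. So $X$ fails cotype $p$, which a uniformly convex norm
of type $p$ would imply by \eqref{eq:uc}.

Let $n$ be large, $i_0=\lceil\ln\ln n\rceil$ and $r=p+1/i_0$. Write
$X=F\oplus Z$, where $F$ consists of the first $i_0$ summands; then
$\dim F\le n$. Clarkson's inequality gives, in each summand of $Z$,
\[\Big(\big\|\tfrac{x+y}2\big\|^r+\big\|\tfrac{x-y}2\big\|^r\Big)^{2/r}
\le\frac{\|x\|^2+\|y\|^2}2.\]
This passes to $Z$ by the triangle inequality in $\ell^{r/2}$.

Let $L=2^{n^3}$, and let $\varphi:T_{n,L}\to X$ be non-contracting and
$D$-Lipschitz, sending the root to $0$. We show $D\gtrsim(\ln n)^{1/p}$, and
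may assume $D\le n$. Partition the ball of radius $n^2$ of $F$ into at most
$(5n^2)^n$ sets of diameter at most $1$. Colour each leaf by the list of sets
visited by the $F$-component of $\varphi$ along its branch. There are at most
$(5n^2)^{n^2}<L$ colours. As in \cite{Matousek}, induction on the depth and the
pigeonhole principle give a complete binary subtree of depth $n$ whose leaves
all have the same colour. On this subtree, the $Z$-component of $\varphi$ sends
vertices $u,v$ of equal depth at least $d(u,v)-1\ge d(u,v)/2$ apart.

We finish with the halving argument of \cite{Kloeckner}. An edge with increment
$x\in Z$ that does not end at a leaf is followed by one with increment $y$ such
that $\|x-y\|\ge1/2$, and then $\|\frac{x+y}2\|^r\le D^r-4^{-r}$. Keep one such
grandchild below each child, every other generation, and divide the map by $2$.
We obtain a map on $T_{\lfloor n/2\rfloor}$ with the same separation property,
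for which $D^r$ has decreased by $4^{-r}$. By iteration,
\[D\ge\tfrac14\lfloor\log_2n\rfloor^{1/r}\gtrsim(\ln n)^{1/p},\]
because $1/p-1/r\le1/\ln\ln n$. By \eqref{eq:code},
$c_X(T_{2n^4})\gtrsim(\ln n)^{1/p}$, which gives \eqref{eq:B}.
\end{proof}

\end{document}
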